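\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dav}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{\large\bf Gaussian measures, unbounded reflectionless potentials\\
and the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
S.~Taniguchi \cite{T} expressed every generalized reflectionless potential
as $\psi(P^\sigma)$, where $P^\sigma$ is a Gaussian measure on the Wiener
space built from a compactly supported measure $\sigma$. We remove the
compactness of the support, and with it the lower bound on the spectrum:
$\sigma\mapsto\psi(P^\sigma)$ is a homeomorphism from the measures with all
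exponential moments onto the closure of the reflectionless potentials in
the sense of distributions. We then show that the KdV equation with initial
value $\psi(P^\sigma)$ has a classical solution on a strip $\R\times J$ if
and only if $\int e^{2x\zeta+2t\zeta^3}\sigma(d\zeta)$ is finite on the
strip. No condition is imposed on solutions at spatial infinity. We also
prove that any two classical solutions of the KdV equation on an open strip
which agree at one time are identical, whatever their growth. An example
shows that this fails when the time is an end point.
\end{abstract}

\section{Introduction}

We work on the path space
$\mathcal{W}=\{w\in C([0,\infty);\R)\,|\,w(0)=0\}$, with locally uniform
convergence, and write $X(x)$ for the coordinate process. For a finite
measure $\sigma$ on $\R$, put $\tilde\sigma(A)=\sigma(-A)$ and
$$
 h_\sigma(x,t)=\int_\R e^{2x\zeta+2t\zeta^3}\sigma(d\zeta)\in[0,\infty],
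 \qquad h_\sigma(x)=h_\sigma(x,0).
$$
Three classes $\Sigma_0\subset\Sigma\subset\Sigma_\infty$ of such measures
will appear: those with finite support, those with compact support, and
those with $h_\sigma(x)<\infty$ for all $x\in\R$. Each
$\sigma\in\Sigma_\infty$ gives a centered Gaussian measure $P^\sigma$ on
$\mathcal{W}$ with covariance
$$
 R_\sigma(x,y)
 =\int_\R\frac{e^{\zeta(x+y)}-e^{\zeta|x-y|}}{2\zeta}\sigma(d\zeta)
 =\int_{|x-y|/2}^{(x+y)/2}h_\sigma(s)\,ds .
$$
The corresponding classes of Gaussian measures are denoted by
$\mathcal{G}_0\subset\mathcal{G}\subset\mathcal{G}_\infty$. Define
\begin{gather*}
 \tau_\sigma(x)=\biggl(\int_{\mathcal{W}}
   \exp\Bigl(-\frac12\int_0^xX(y)^2dy\Bigr)dP^\sigma\biggr)^{-2},\quad
 \tau_\sigma(-x)=\tau_{\tilde\sigma}(x),\quad x\ge0,\\
 \psi(P^\sigma)=-2\Bigl(\frac{d}{dx}\Bigr)^2\log\tau_\sigma .
\end{gather*}

Following an idea of S.~Kotani, N.~Ikeda and S.~Taniguchi \cite{IT} found
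that $\psi$ sends $\mathcal{G}_0$ into the space $\Xi_0$ of reflectionless
potentials. Taniguchi \cite{T} proved that $\psi:\mathcal{G}_0\to\Xi_0$ is
bijective, that $\psi(P^{\sigma_n})$ converges locally uniformly when
$\sigma_n\in\Sigma_0$ converge vaguely with supports in a fixed compact
set, and that $\psi(\mathcal{G})=\Xi$. Here $\Xi$ consists of the locally
uniform limits of reflectionless potentials whose spectra have a common
lower bound. The same bound underlies the analytic theory of $\Xi$ due to
D.~Lundina \cite{L} and V.~Marchenko \cite{M}; see also \cite{HMR,K}.

Our first aim is to dispense with this bound. Let $\Xi_\infty$ be the set of
all limits, in the sense of distributions, of sequences in $\Xi_0$. We show
that $\psi$ is a homeomorphism of $\mathcal{G}_\infty$ onto $\Xi_\infty$,
and we characterize $\Xi_\infty$ by Weyl functions. See
Theorems~\ref{thm.homeo} and \ref{thm.weyl}.

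Our second and main aim is to decide when the KdV equation
\begin{equation}\label{kdv}
 u_t=\frac14u_{xxx}-\frac32uu_x
\end{equation}
can be solved with an initial value in $\Xi_\infty$. By a \emph{classical
solution} on $\R\times J$, $J$ being a nondegenerate interval, we mean a
real solution for which $u,u_x,u_{xx},u_{xxx},u_t$ are continuous on
$\R\times J$. Nothing is assumed as $|x|\to\infty$. Initial values in $\Xi$
give global solutions (\cite{M,K}). Recently X.~Kong, S.~Kotani and
S.~Zhang \cite{KKZ} constructed global flows of the KdV hierarchy for a
class of potentials, not necessarily reflectionless, whose spectra may be
unbounded below. For (\ref{kdv}) they assume an asymptotic expansion of the
Weyl functions, and that the two half-line spectral measures integrate
$e^{c|\lambda|^{3/2}}$ over $(-\infty,0)$ for every $c>0$. On $\Xi_\infty$
we obtain a necessary and sufficient condition, for every interval $J\ni0$:
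a classical solution with initial value $\psi(P^\sigma)$ exists on
$\R\times J$ exactly when $h_\sigma$ is finite there. See
Theorem~\ref{thm.exist}.

The third aim is uniqueness, for arbitrary initial values. A.~Chapouto,
R.~Killip and M.~Vi\c{s}an \cite{CKV} proved it for bounded solutions,
without any smoothness. It is also known in the classes of sublinearly
growing functions of I.~Bondareva and M.~Shubin (see
\cite[Appendix~B]{KPST}). On the other hand, it fails for the linear
equation $u_t=u_{xxx}/4$ when the growth is unrestricted, and A.~Cohen and
T.~Kappeler \cite{CK} found nonzero smooth solutions of the KdV equation
with zero initial value on a region $\{0<t<H(x)\}$. We show that on a full
strip classical solutions are unique with no condition at infinity,
provided the initial time is interior to $J$. At an end point of $J$ a
limit point condition on the initial value suffices, and it cannot be
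omitted. We also show that the spectral condition of \cite{KKZ} is
necessary for a global classical solution. See Theorem~\ref{thm.uniq}.

Two monotonicity properties carry the proofs. One is a local identity for
the Lax pair from which the potential has disappeared
(Lemma~\ref{lem.mono}). The other concerns the evolution of $\sigma$
(Lemma~\ref{lem.apriori}).

In Sect.~\ref{sec:2} we recall what is needed from \cite{T} and identify
$\Xi_\infty$ with $\mathcal{G}_\infty$. Sect.~\ref{sec:3} studies Weyl
functions and their evolution along classical solutions. Uniqueness is
treated in Sect.~\ref{sec:4}, and existence in Sect.~\ref{sec:5}.

\section{Reflectionless potentials and their limits}
\label{sec:2}

We first collect known facts. Given
$\mathbf{s}=\{\eta_j,m_j\}_{1\le j\le n}$ with $0<\eta_1<\dots<\eta_n$ and
$m_j>0$, put
$$
 u_{\mathbf{s}}=-2\Bigl(\frac{d}{dx}\Bigr)^2\log\det(I+G_{\mathbf{s}}),
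 \qquad
 G_{\mathbf{s}}(x)=\biggl(
 \frac{\sqrt{m_im_j}\,e^{-(\eta_i+\eta_j)x}}{\eta_i+\eta_j}\biggr)_{i,j}.
$$
These functions form $\Xi_0$. We allow $n=0$, which corresponds to $u=0$
and $\sigma=0$. Replacing $m_j$ by $m_je^{-2\eta_jx}$ translates
$u_{\mathbf{s}}$ by $x$. Replacing it by $m_je^{-2\eta_j^3t}$ gives the
multi-soliton solution of (\ref{kdv}). Set
$$
 M_\sigma(k)=k+\int_\R\frac{\sigma(d\zeta)}{\zeta-k}.
$$
We use the following two results.

\medskip\noindent
(A) $\psi:\mathcal{G}_0\to\Xi_0$ is bijective (\cite[Theorem~1]{T}).

\smallskip\noindent
(B) Let $\sigma\in\Sigma_0$ and $u=\psi(P^\sigma)=u_{\mathbf{s}}$. Then
$\operatorname{supp}\sigma\subset[-\eta_n,\eta_n]$. If $k\notin\R$ and
$\pm\Re k>0$, the solution of $-\phi''+u\phi=-k^2\phi$ with
$\phi\sim e^{-kx}$ as $x\to\pm\infty$ satisfies
$-\phi'(0)/\phi(0)=M_\sigma(k)$.

\medskip\noindent
Fact (B) is due to Marchenko \cite{M}. In the notation of the proof of
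\cite[Theorem~1]{T}, $\phi$ is a multiple of
$e^{-kx}\prod_j(k-\lambda_j(x))$ and
$\sigma=-\sum_j\lambda_j'(0)\delta_{\lambda_j(0)}$.

For $u\in\Xi_0$, let $\sigma_x\in\Sigma_0$ correspond to $u(x+\cdot)$, and
let $s_j(x)=\int\zeta^j\sigma_x(d\zeta)$. By (B), $M=M_{\sigma_x}(k)$ solves
\begin{equation}\label{ric.x}
 M_x=M^2-k^2-u .
\end{equation}
Comparing Laurent coefficients at $k=\infty$, one obtains the known
recursion (cf.~\cite{M,HMR})
\begin{equation}\label{mom.x}
 u=-2s_0,\qquad \partial_xs_j=2s_{j+1}-\sum_{p+q=j-1}s_ps_q .
\end{equation}
Thus $u\le0$, and $s_j$ is a universal polynomial in $u,u',\dots,u^{(j)}$.

Now let $\sigma\in\Sigma_\infty$. If $W$ is a white noise with intensity
$\sigma(d\zeta)dy$, the process
$\int_{\R\times[0,x]}e^{\zeta(x-y)}W(d\zeta,dy)$ has covariance $R_\sigma$.
Since $R_\sigma$ is locally Lipschitz, the process has a continuous
version, whose law is $P^\sigma$. As $R_\sigma(x,x)=\int_0^xh_\sigma(s)ds$
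and $h_\sigma$ is entire, $P^\sigma$ determines $\sigma$.

We write $\sigma_n\to\sigma$ in $\Sigma_\infty$ if
$h_{\sigma_n}(x)\to h_\sigma(x)$ for all $x\in\R$. This is equivalent to
weak convergence together with $\sup_nh_{\sigma_n}(x)<\infty$ for all $x$.
It implies the convergence of all moments, and the locally uniform
convergence of $h_{\sigma_n}$. Any sequence with
$\sup_nh_{\sigma_n}(x)<\infty$ for all $x$ has a convergent subsequence.

Let $\sigma^{(n)}\in\Sigma_0$ be the image of $\sigma|_{[-n,n]}$ under
rounding toward $0$ to $n^{-1}\mathbf{Z}$. After rounding, the integrand of
$h_\sigma(x,t)$ is at most $(1+e^{2x\zeta})(1+e^{2t\zeta^3})$. Hence
$\sigma^{(n)}\to\sigma$ in $\Sigma_\infty$, and
\begin{equation}\label{round}
 h_{\sigma^{(n)}}(x,t)\le
 h_\sigma(0,0)+h_\sigma(x,0)+h_\sigma(0,t)+h_\sigma(x,t).
\end{equation}
Below, convergence in $C^\infty$ means locally uniform convergence of all
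derivatives.

\begin{thm}\label{thm.homeo}
(i) For $\sigma\in\Sigma_\infty$, $\tau_\sigma$ extends to an entire
function, and $\psi(P^\sigma)$ is real analytic and nonpositive. The mapping
$\psi:\mathcal{G}_\infty\to\Xi_\infty$ is bijective.
\\
(ii) For $\sigma_n,\sigma\in\Sigma_\infty$, the following are equivalent:

(a) $\sigma_n\to\sigma$ in $\Sigma_\infty$;

(b) $P^{\sigma_n}\to P^\sigma$ and
$P^{\tilde\sigma_n}\to P^{\tilde\sigma}$ weakly;

(c) $\psi(P^{\sigma_n})\to\psi(P^\sigma)$ in $C^\infty$;

(d) $\psi(P^{\sigma_n})\to\psi(P^\sigma)$ in the sense of distributions.
\\
(iii) Every sequence in $\Xi_\infty$ which is bounded in
$L^1_{\rm loc}(\R)$ has a subsequence converging in $C^\infty$ to an element
of $\Xi_\infty$.
\end{thm}

\begin{rem}
The class $\Sigma_\infty$ is the largest on which both $P^\sigma$ and
$P^{\tilde\sigma}$ exist, since
\begin{equation}\label{var}
 R_\sigma(x,x)+R_{\tilde\sigma}(x,x)
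 =\int_\R\frac{\sinh2x\zeta}{\zeta}\,\sigma(d\zeta).
\end{equation}
By (i) and \cite{T}, $\psi(P^\sigma)\notin\Xi$ whenever the support of
$\sigma$ is unbounded.
\end{rem}

\begin{lem}\label{lem.tau}
For $\sigma\in\Sigma_\infty$, put
$H_\sigma(x)=\int_0^x(x-y)h_\sigma(y)dy$. Then $\tau_\sigma$ extends to an
entire function, and
\begin{equation}\label{tau.bd}
 1+H_\sigma(x)\le\tau_\sigma(x),\qquad
 |\tau_\sigma(x+iy)|\le e^{H_\sigma(x)},\qquad x,y\in\R .
\end{equation}
If $\sigma_n\to\sigma$ in $\Sigma_\infty$, then
$\tau_{\sigma_n}\to\tau_\sigma$ locally uniformly on $\mathbf{C}$.
\end{lem}

\begin{proof}
For $x\ge0$, the operator $A$ on $L^2(0,x)$ with kernel $R_\sigma$ is
nonnegative and has trace $H_\sigma(x)$. Expanding $X$ in its
eigenfunctions gives $\tau_\sigma(x)=\det(I+A)$. Since
$H_{\tilde\sigma}(x)=H_\sigma(-x)$, we get (\ref{tau.bd}) for $y=0$ and all
$x\in\R$. If $\sigma_n\to\sigma$, then $R_{\sigma_n}\to R_\sigma$ and
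$R_{\tilde\sigma_n}\to R_{\tilde\sigma}$ locally uniformly. Fredholm's series
and Hadamard's inequality then give $\tau_{\sigma_n}\to\tau_\sigma$
pointwise on $\R$.

Let $\sigma\in\Sigma_0$ and $\psi(P^\sigma)=u_{\mathbf{s}}$. As
$\log\tau_\sigma(x)=O(x^2)$ at $0$, we have
\begin{equation}\label{logtau}
 \log\tau_\sigma(x)=-\frac12\int_0^x(x-y)\psi(P^\sigma)(y)\,dy,
 \qquad x\in\R .
\end{equation}
Hence $\tau_\sigma(x)=e^{\alpha+\beta x}\det(I+G_{\mathbf{s}}(x))$ with
$\alpha,\beta\in\R$. Each principal minor of the Gram matrix
$G_{\mathbf{s}}(x)$ is a positive multiple of a real exponential. So
$\tau_\sigma$ is a positive combination of real exponentials, and
$|\tau_\sigma(x+iy)|\le\tau_\sigma(x)$. This proves (\ref{tau.bd}) on
$\Sigma_0$. Vitali's theorem, applied to $\tau_{\sigma^{(n)}}$, gives the
entire extension and (\ref{tau.bd}) on $\Sigma_\infty$. A second application
gives the last assertion.
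\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.homeo}]
Since $\tau_\sigma\ge1$ on $\R$, Lemma~\ref{lem.tau} shows that
$\psi(P^\sigma)$ is real analytic and that (a) implies (c). Using
$\sigma^{(n)}$, we see that $\psi(P^\sigma)$ is nonpositive, belongs to
$\Xi_\infty$, and satisfies (\ref{logtau}). We also see that the moments of
$\sigma$ are the universal polynomials from (\ref{mom.x}) in the derivatives
of $\psi(P^\sigma)$ at $0$. The moments determine the entire function
$h_\sigma$, and hence $\sigma$. Thus $\psi$ is injective.

Suppose that $\{\psi(P^{\sigma_n})\}$ is bounded in $L^1_{\rm loc}$. By
(\ref{logtau}) and (\ref{tau.bd}),
$$
 \int_\R\frac{\sinh^2L\zeta}{\zeta^2}\,\sigma_n(d\zeta)
 =H_{\sigma_n}(L)+H_{\sigma_n}(-L)
$$
is bounded in $n$ for each $L>0$. Hence so is $h_{\sigma_n}(x)$ for
$|x|<L$, and $\{\sigma_n\}$ has a subsequence converging in $\Sigma_\infty$.
A sequence of nonpositive functions converging in the sense of
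distributions is bounded in $L^1_{\rm loc}$. Together with (A), this proves
that $\psi$ is onto $\Xi_\infty$, and then (iii). Together with the
injectivity, it proves that (d) implies (a). Clearly (c) implies (d).

Under (a), the covariances converge and are locally Lipschitz uniformly in
$n$, so Kolmogorov's tightness criterion gives (b). Under (b), the variances
of $X(x)$ converge. By (\ref{var}), every subsequence of $\{\sigma_n\}$ has
a limit point in $\Sigma_\infty$, and the variances identify it with
$\sigma$. This gives (a).
\end{proof}

\section{Weyl functions}
\label{sec:3}

\subsection{A fixed potential}

Let $u$ be real and locally integrable on $\R$. Put
$Q_\pm=\{k\,|\,\Im k>0,\ \pm\Re k>0\}$ and $Q=Q_+\cup Q_-$. Throughout,
$\lambda=-k^2$. For $k\in Q$ and a solution of $-\phi''+u\phi=\lambda\phi$,
set
$$
 E=\frac{\Im(\overline\phi\phi')}{\Im\lambda},\qquad\mbox{so that}\qquad
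 E'=-|\phi|^2 .
$$
We call a holomorphic function $M$ on $Q$ a \emph{Weyl function} of $u$ if,
for every $k\in Q_\pm$, the solution with $\phi(0)=1$, $\phi'(0)=-M(k)$
satisfies $\pm E\ge0$ on $\R$. As $E$ is strictly decreasing, the inequality
is then strict. Hence $\phi$ has no zeros, and $M(x,k)=-\phi'(x)/\phi(x)$
has positive imaginary part, solves (\ref{ric.x}), and is a Weyl function of
$u(x+\cdot)$. We extend $M$ by $M(\overline k)=\overline{M(k)}$. Then
$-M(\sqrt{-\lambda})$, with $\Re\sqrt{-\lambda}>0$, is a Herglotz function
of $\lambda$, so that
\begin{equation}\label{herg}
 -M(k)=c_0+c_1\lambda+\int_\R
 \Bigl(\frac1{\xi-\lambda}-\frac{\xi}{1+\xi^2}\Bigr)\rho(d\xi),
 \qquad \Re k>0,
\end{equation}
for a measure $\rho$ integrating $(1+\xi^2)^{-1}$.

We recall Weyl's alternative (\cite[Chapter~9]{CL}). Either all solutions
are square integrable near $+\infty$ for all $\lambda$, or $u$ is
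\emph{limit point at $+\infty$}. In the latter case, for each $k\in Q_+$
exactly one value $M(k)$ gives $E\ge0$, this value is holomorphic in $k$,
and $\rho$ is the Dirichlet spectral measure of $-(d/dx)^2+u$ on
$(0,\infty)$. The end $-\infty$ is related to $Q_-$ in the same way. In
particular, a potential which is limit point at both ends has exactly one
Weyl function.

It is convenient to use the variable $z=(k-M)/(k+M)$. Since $\Im M>0$ and by
(\ref{ric.x}),
\begin{gather}
 |z|\le1+\frac2{\sin\arg k},\qquad k\in Q,\label{z.bd}\\
 z_x=2kz+\frac{u}{2k}(1+z)^2 .\label{z.x}
\end{gather}
The next lemma is standard.

\begin{lem}\label{lem.asym}
As $k\to\infty$ along a ray in $Q$, $M(x,k)=k+o(1)$ locally uniformly in
$x$. If $u$ is $C^1$, then $M(x,k)=k+u(x)/(2k)+O(|k|^{-2})$, with constants
depending only on the ray and on a bound for the $C^1$ norm of $u$ on
$[x-2,x+2]$.
\end{lem}

\begin{proof}
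For $k\in Q_\pm$, (\ref{z.x}) gives
$$
 z(x)=e^{\mp2k}z(x\pm1)
 -\frac1{2k}\int_x^{x\pm1}e^{-2k(y-x)}u(y)(1+z(y))^2dy .
$$
By (\ref{z.bd}), $z=o(|k|^{-1})$, and $z=O(|k|^{-2})$ if $u$ is locally
bounded. Substituting this back yields $z=-u/(4k^2)+O(|k|^{-3})$ for
$u\in C^1$. Now use $M=k(1-z)/(1+z)$.
\end{proof}

The following Liouville-type argument is modeled on the proof of the
Borg--Marchenko theorem in \cite{B}.

\begin{lem}\label{lem.rigid}
Let $M_1,M_2$ be Weyl functions of two potentials. Let $Y(\lambda)$ be an
entire $2\times2$ matrix function of finite order, real on $\R$, with
$\det Y=1$. Suppose that
$$
 Y(-k^2)\begin{pmatrix}1\\-M_2(k)\end{pmatrix}
 =\gamma(k)\begin{pmatrix}1\\-M_1(k)\end{pmatrix},\qquad k\in Q,
$$
where $\gamma(k)=O(1)$ as $k\to\infty$ along each ray in $Q$. Then
$M_1=M_2$.
\end{lem}

\begin{proof}
By conjugation, the hypothesis extends to all $k\notin\R\cup i\R$. By the
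Phragm\'en--Lindel\"of theorem, an entire function of finite order which is
bounded on every nonreal ray from $0$ is constant. The first rows at $k$
and $-k$ give
$$
 Y_{12}(-k^2)\{M_2(-k)-M_2(k)\}=\gamma(k)-\gamma(-k).
$$
By Lemma~\ref{lem.asym}, $Y_{12}\to0$ on nonreal rays, so $Y_{12}=0$. Then
$Y_{11}=\gamma$ is a constant $c$, and $Y_{22}=1/c$. The second row gives
$Y_{21}(-k^2)=M_2/c-cM_1=(1/c-c)k+o(1)$. The left side is even in $k$, so
$c^2=1$. Hence $Y_{21}=0$ and $M_1=M_2$.
\end{proof}

\subsection{Evolution along a classical solution}

Let $u$ be a classical solution on $\R\times[0,T]$, $T>0$. Equation
(\ref{kdv}) is the compatibility condition of the Lax system
\begin{equation}\label{lax}
\begin{gathered}
 \phi_{xx}=(u-\lambda)\phi,\qquad
 \phi_t=-\Bigl(\lambda+\frac u2\Bigr)\phi_x+\frac{u_x}4\phi,\\
 (\phi_x)_t=-\frac{u_x}4\phi_x
 +\Bigl(\lambda^2-\frac{\lambda u}2-\frac{u^2}2+\frac{u_{xx}}4\Bigr)\phi .
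\end{gathered}
\end{equation}
Thus any value of $(\phi,\phi_x)$ at one point extends uniquely to a $C^1$
solution on the strip. The transfer matrices are entire of finite order in
$\lambda$, are real for real $\lambda$, and have determinant $1$.

The following weighted identity is in the spirit of Kato's local smoothing
\cite{Kato}. Its useful feature is that it involves neither $u$ nor any
boundary term.

\begin{lem}\label{lem.mono}
Let $\lambda\notin\R$ with $a=\Re\lambda>0$, and let $\phi$ solve
(\ref{lax}). For $y\in\R$, put $\chi(x)=\cos(\sqrt{2a}(x-y))$ and
$I_y=\{x\,|\,\sqrt{2a}\,|x-y|\le\pi/2\}$. Then
\begin{equation}\label{mono}
 \frac{d}{dt}\int_{I_y}\chi^3E\,dx
 =\frac32\int_{I_y}\chi\,|(\chi\phi)_x|^2dx .
\end{equation}
\end{lem}

\begin{proof}
By (\ref{lax}),
$$
 E_t=|\phi_x|^2+\Bigl(2a-\frac u2\Bigr)|\phi|^2,\qquad
 (|\phi|^2)_{xx}=2|\phi_x|^2+2(u-a)|\phi|^2 .
$$
Eliminating $u$, we get
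$$
 E_t=\frac32|\phi_x|^2+\frac32a|\phi|^2-\frac14(|\phi|^2)_{xx}.
$$
The functions $\chi^3$ and $\chi^2\chi'$ vanish at the ends of $I_y$, and
$\chi''=-2a\chi$. Integration by parts therefore turns each side of
(\ref{mono}) into
$$
 \frac32\int_{I_y}\bigl\{\chi^3|\phi_x|^2
 +(2a\chi^3-\chi\chi'^2)|\phi|^2\bigr\}dx .
$$
\end{proof}

For solutions obeying global bounds, the evolution of Weyl functions is
known; see \cite{R,LY}. Lemma~\ref{lem.mono} makes such bounds unnecessary.

\begin{prop}\label{prop.trans}
Let $u$ be a classical solution on $\R\times[0,T]$.
\\
(i) $u(\cdot,t)$ is limit point at $+\infty$ for $0\le t<T$, and at
$-\infty$ for $0<t\le T$.
\\
(ii) There is a nowhere vanishing solution $\phi(x,t,k)$ of (\ref{lax}),
holomorphic in $k\in Q$, such that $M(x,t,\cdot)=-\phi_x/\phi$ is a Weyl
function of $u(x+\cdot,t)$ for every $(x,t)\in\R\times[0,T]$.
\end{prop}

\begin{proof}
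The change $(x,t)\mapsto(-x,T-t)$ preserves (\ref{kdv}) and (\ref{lax}), and
reverses the sign of $E$. It is therefore enough to treat $+\infty$ and
$Q_+$.

Let $\lambda$ be as in Lemma~\ref{lem.mono}. Since $E$ decreases in $x$, the
limit $E(+\infty,t)\in[-\infty,\infty)$ exists. Integrating (\ref{mono}) and
letting $y\to\infty$, we obtain
\begin{equation}\label{E.inf}
 E(x,t)\ge E(+\infty,t)\ge E(+\infty,t_0),\qquad t_0\le t\le T .
\end{equation}

(i) Suppose that $u(\cdot,t_0)$ is not limit point at $+\infty$ for some
$t_0<T$. Take solutions $\phi_1,\phi_2$ of (\ref{lax}) with Wronskian $1$.
Both are square integrable near $+\infty$ at time $t_0$, so
$E_j(+\infty,t_0)>-\infty$. By (\ref{E.inf}) and $E_j(x,t)\le E_j(0,t)$, the
functions $E_j$ are bounded on $[0,\infty)\times[t_0,T]$. From
$\partial_xE_j=-|\phi_j|^2$ and (\ref{mono}) we deduce
$$
 \int_{t_0}^T\!\!\int_0^\infty|\phi_j|^2dxdt<\infty,\qquad
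 \limsup_{y\to\infty}
 \int_{t_0}^T\!\!\int_{I_y}\chi|(\chi\phi_j)_x|^2dxdt<\infty .
$$
Now integrate the identity
$\chi^2=\chi\phi_1(\chi\phi_2)_x-\chi\phi_2(\chi\phi_1)_x$ over
$I_y\times[t_0,T]$. The left side gives a positive number independent of
$y$. By the Schwarz inequality, the right side tends to $0$ as $y\to\infty$.
This is a contradiction.

(ii) For $t<T$ and $k\in Q_+$, let $N_t(k)$ be the unique value of the Weyl
function of $u(\cdot,t)$, given by (i). Let $\phi$ solve (\ref{lax}) with
$(\phi,\phi_x)=(1,-N_0(k))$ at the origin. If $\Re\lambda>0$, then $E\ge0$
on the strip by (\ref{E.inf}), and hence
$$
 \phi_x(0,t,k)+N_t(k)\phi(0,t,k)=0,\qquad t<T .
$$
The left side is holomorphic in $k$, so it vanishes on all of $Q_+$. Thus
$E\ge0$ for all $k\in Q_+$ and $t<T$, and by continuity also for $t=T$. As
before, the inequality is strict and $\phi$ has no zeros.
\end{proof}

By (\ref{lax}), the function $M$ of Proposition~\ref{prop.trans} and the
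corresponding $z$ satisfy
\begin{gather}
 M_t=\partial_x\Bigl\{\Bigl(k^2-\frac u2\Bigr)M-\frac{u_x}4\Bigr\},
 \label{ric.t}\\
 z_t=\Bigl(k^2-\frac u2\Bigr)\Bigl\{2kz+\frac u{2k}(1+z)^2\Bigr\}
 +\frac{u_x}4(1-z^2)+\frac{u_{xx}}{8k}(1+z)^2 .\label{z.t}
\end{gather}

\subsection{The negative spectrum}

For $T=0$, the next estimate is a classical property of spectral measures
due to Marchenko (cf.~\cite{Mbook}). One proof covers both cases.

\begin{lem}\label{lem.tail}
Either let $T=0$ and let $M$ be a Weyl function of a locally integrable
potential, or let $T>0$ and let $M=M(0,0,\cdot)$ be as in
Proposition~\ref{prop.trans}. Then the measure $\rho$ in (\ref{herg})
satisfies
\begin{equation}\label{tail}
 \int_{(-\infty,0)}\exp\bigl(2T|\xi|^{3/2}+2x|\xi|^{1/2}\bigr)\rho(d\xi)
 <\infty\qquad\mbox{for all }x\in\R .
\end{equation}
\end{lem}

\begin{proof}
Let $L>0$, and consider the path from $(0,0)$ to $(0,T)$ and then to
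$(L,T)$. The first leg is absent if $T=0$. On the second leg $z$ solves
(\ref{z.x}). On the first leg (\ref{z.t}) has the form
$$
 z_t=2k^3z+\alpha_0+\alpha_1z+\alpha_2z^2,\qquad
 |\alpha_j|\le C_1|k|\quad(|k|\ge1),
$$
where $C_1$ does not depend on $L$.

Put $S=\{|k|\ge r,\ |\arg k|\le\pi/10\}$, where $\Re k^3\ge|k|^3/2$. For
$k\in S$, solve the same two equations backward along the path, starting
from the value $0$ at $(L,T)$, and call the solution $z^*$. We claim that
$|z^*|\le1/2$ on the whole path if $r$ is large. On the second leg, as long
as $|z^*|\le1/2$, variation of constants gives
$|z^*|\le\frac9{8r}\int_0^L|u|\,dx\le\frac14$. On the first leg,
$\partial_t|z^*|\ge\Re k^3-2C_1|k|>0$ whenever $|z^*|=1/2$, so the backward
solution cannot leave the disc. This proves the claim.

Let $M^*=k(1-z^*)/(1+z^*)$, evaluated at the origin. It is holomorphic near
$S$, $|M^*|\le3|k|$ on $S$, and $M^*(\overline k)=\overline{M^*(k)}$. On the
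ray $\arg k=\pi/10$, $z$ is bounded along the path by (\ref{z.bd}), and
$d=z-z^*$ solves
$$
 d_t=\{2k^3+\alpha_1+\alpha_2(z+z^*)\}d,\qquad
 d_x=\Bigl\{2k+\frac u{2k}(2+z+z^*)\Bigr\}d
$$
on the respective legs. Moreover $M-M^*=-(k+M)d/(1+z^*)$. Using
Lemma~\ref{lem.asym} and conjugation, we obtain on both boundary rays of $S$
\begin{equation}\label{close}
 |M-M^*|\le C|k|\exp(-2T\Re k^3-2L\Re k+C_0|k|).
\end{equation}
Here $C$ may depend on $L$, but $C_0\ge0$ does not.

Given $x\ge0$, choose $L=x+C_0+1$, and for $\varepsilon>0$ put
$$
 F_\varepsilon(k)=(k-r)^2\exp(2Tk^3+2xk-\varepsilon k^4).
$$
Since $\Re k^4\ge|k|^4\cos(2\pi/5)$ on $S$, $F_\varepsilon$ decays rapidly
there, and $|F_\varepsilon|\le|F_0|$. Cauchy's theorem gives
$\int_{\partial S}F_\varepsilon M^*dk=0$. The integrand in (\ref{herg}) is
bounded by $2(1+|\lambda|^2)/\{|\Im\lambda|(1+\xi^2)\}$, and $F_\varepsilon$
vanishes at the only real point $r$ of $\partial S$. So Fubini's theorem
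applies, and the residue theorem yields
$$
 \int_{(-\infty,-r^2)}
 \frac{F_\varepsilon(|\xi|^{1/2})}{2|\xi|^{1/2}}\rho(d\xi)
 =-\frac1{2\pi i}\int_{\partial S}F_\varepsilon(M-M^*)\,dk .
$$
The last integrand is bounded on the arc, and by (\ref{close}) it is
$O(|k|^3e^{-|k|})$ on the rays, uniformly in $\varepsilon$. Letting
$\varepsilon\downarrow0$ proves (\ref{tail}).
\end{proof}

Suppose that a Weyl function $M$ extends holomorphically across the positive
imaginary axis. Then it is a Herglotz function of $k$. If $\sigma$ is its
representing measure, Stieltjes inversion shows that
\begin{equation}\label{rho.sigma}
 \rho(d\xi)=2\zeta\,\sigma(d\zeta),\qquad \xi=-\zeta^2,\quad\zeta>0 .
\end{equation}
For limit point potentials, the existence of this extension is the usual
notion of being reflectionless on $(0,\infty)$. The next theorem extends the
description of $\Xi$ in \cite{M,HMR} to spectra unbounded below.

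\begin{thm}\label{thm.weyl}
A real locally integrable function $u$ belongs to $\Xi_\infty$ if and only
if it has a Weyl function extending holomorphically to the upper half plane.
For $u=\psi(P^\sigma)$, this Weyl function is $M_\sigma$.
\end{thm}

\begin{proof}
By (B), $M_\sigma$ is a Weyl function of $\psi(P^\sigma)$ when
$\sigma\in\Sigma_0$. The inequality $\pm E\ge0$ passes to the limit along
$\sigma^{(n)}$, so the same holds for all $\sigma\in\Sigma_\infty$.

Conversely, let $M$ be such a Weyl function of $u$, with representing
measure $\sigma$. Apply Lemma~\ref{lem.tail} with $T=0$ and
(\ref{rho.sigma}) to $u$, and also to $u(-\,\cdot)$, which has the Weyl
function $-M(-k)$. This shows that $\sigma\in\Sigma_\infty$. Hence
$M-M_\sigma$ is affine, and it vanishes by Lemma~\ref{lem.asym}.

Thus $u_1=u$ and $u_2=\psi(P^\sigma)$ share the Weyl function $M$. Let
$M_j(x,k)$ be the corresponding solutions of (\ref{ric.x}), and let $\Psi_j$
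be the transfer matrices from $0$ to $x$. Lemma~\ref{lem.rigid} applies to
$M_j(x,\cdot)$ and $Y=\Psi_1\Psi_2^{-1}$, because
$\gamma=\exp\int_0^x(M_2-M_1)dy\to1$ by Lemma~\ref{lem.asym}. So
$M_1(x,k)=M_2(x,k)$ for all $x$, and (\ref{ric.x}) gives $u_1=u_2$ a.e.
\end{proof}

\section{Uniqueness for the KdV equation}
\label{sec:4}

In this section the initial value need not be reflectionless.

\begin{thm}\label{thm.uniq}
(i) If two classical solutions on $\R\times J$ agree at a time interior to
$J$, then they agree on $\R\times J$.
\\
(ii) If $u_0$ is limit point at $-\infty$, there is at most one classical
solution on $\R\times[0,T]$ with initial value $u_0$.
\\
(iii) If $u_0$ is the initial value of a classical solution on
$\R\times[0,T]$, then $u_0$ is limit point at $+\infty$, and its Dirichlet
spectral measure $\rho$ on $(0,\infty)$ satisfies (\ref{tail}).
\\
(iv) There are two $C^\infty$ solutions on $\R\times[0,\infty)$ which have
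the same initial value $u_0\in\Xi_\infty$ and differ at every time $t>0$.
\end{thm}

\begin{rem}
(a) The hypothesis of (ii) holds if $u_0(x)\ge-C(1+x^2)$ for $x\le0$
(\cite[Chapter~9]{CL}). In particular, a classical solution on a strip with
zero initial value vanishes, so the phenomenon of \cite{CK} does not occur
on any strip.

\noindent
(b) Apply (iii) to $u(x,t)$ and $u(-x,-t)$. It follows that condition (M.3)
of \cite{KKZ}, with $M=3$, holds for the initial value of every classical
solution on $\R^2$.
\end{rem}

The proof rests on two further lemmas.

\begin{lem}\label{lem.uniq}
Let $u_1,u_2$ be classical solutions on $\R\times[0,T]$ with the same
initial value, and let $\phi_j,M_j$ be as in Proposition~\ref{prop.trans}.
If $M_1(0,0,\cdot)=M_2(0,0,\cdot)$, then $u_1=u_2$.
\end{lem}

\begin{proof}
Fix $(x,t)$. By (\ref{ric.x}), $M_1(x,0,\cdot)=M_2(x,0,\cdot)$. Normalize
$\phi_j(x,0,k)=1$, and let $\Psi_j$ be the transfer matrix of (\ref{lax})
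from $(x,0)$ to $(x,t)$. The relation in Lemma~\ref{lem.rigid} then holds
for $M_j(x,t,\cdot)$, with $Y=\Psi_1\Psi_2^{-1}$ and
$\gamma=\phi_1(x,t,k)/\phi_2(x,t,k)$. By Lemma~\ref{lem.asym}, along each
ray in $Q$,
$$
 \frac{\partial_t\phi_j}{\phi_j}
 =-\Bigl(k^2-\frac{u_j}2\Bigr)M_j+\frac{\partial_xu_j}4=-k^3+O(1)
$$
uniformly on $\{x\}\times[0,T]$. Hence $\gamma=O(1)$, and
$M_1(x,t,\cdot)=M_2(x,t,\cdot)$. Lemma~\ref{lem.asym} now gives
$u_1(x,t)=u_2(x,t)$.
\end{proof}

As in \cite{CK}, the example for (iv) comes from non-uniqueness for the
linear equation, through the following classical fact (\cite{ZS,P}; see
\cite{Mbook} for the Marchenko equation).

\medskip\noindent
(C) Let $\Omega(s,t)$ be a real $C^\infty$ solution of
$\Omega_t=2\Omega_{sss}$ on $\R\times[0,\infty)$. Assume that $\Omega$ and
its derivatives decay faster than any power as $s\to+\infty$, locally
uniformly in $t$. Let $A_{x,t}$ be the operator on $L^2(x,\infty)$ with
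kernel $\Omega(y+y',t)$. If $I+A_{x,t}$ is strictly positive for all
$(x,t)$, then $u=-2\partial_x^2\log\det(I+A_{x,t})$ is a $C^\infty$ solution
of (\ref{kdv}). Moreover, at each time the solution $K$ of
$$
 K(x,y)+\Omega(x+y)+\int_x^\infty K(x,y')\Omega(y'+y)dy'=0,\qquad y\ge x,
$$
is the kernel representing the right Jost solution of $u(\cdot,t)$.

\medskip\noindent
For $y=x$ this is a Volterra equation for $\Omega$. Hence $u(\cdot,t)$
determines $\Omega(\cdot,t)$. To keep $I+A_{x,t}$ positive on the whole half
plane, we use a contour rotation of the kind found in Stieltjes' examples of
indeterminate moment problems.

\begin{lem}\label{lem.example}
Theorem~\ref{thm.uniq}\,(iv) holds.
\end{lem}

\begin{proof}
On the closed first quadrant define
$$
 g(\kappa)=\frac14\exp(-\omega^{3/2}-\omega^{-1}),\qquad
 \omega=e^{-i\pi/4}\kappa .
$$
As $|\arg\omega|\le\pi/4$, we have
$|g(\kappa)|\le\frac14\exp\{-(|\kappa|^{3/2}+|\kappa|^{-1})/3\}$. Let $g_+$
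and $g_-$ be the positive and negative parts of $\Re g$ on $(0,\infty)$, and
for $t\ge0$ put
\begin{align*}
 \Omega_\pm(s,t)&=\int_0^\infty g_\pm(\kappa)
   e^{-\kappa s-2\kappa^3t}d\kappa,\\
 \Omega_0(s,t)&=\Re\int_0^\infty ig(iy)e^{-iys+2iy^3t}dy .
\end{align*}
All three functions are smooth solutions of $\Omega_t=2\Omega_{sss}$ with
the decay required in (C). For $\Omega_\pm$ this follows from the bound on
$g$. For $\Omega_0$, note that $g(iy)e^{2iy^3t}$, extended by $0$ to
$y\le0$, is a Schwartz function.

The operators associated with $\Omega_\pm$ are nonnegative. For real $f$,
the quadratic form associated with $\Omega_0$ is at most
$\frac14\int_0^\infty|\hat f(y)|^2dy=\frac\pi4\|f\|^2$ in modulus, where
$\hat f(y)=\int e^{-iys}f(s)ds$. Since $\pi/4<1$, (C) applies to $\Omega_-$
and to $\Omega_+-\Omega_0$. Call the resulting solutions $u_1$ and $u_2$.

Rotating the contour in $\int_0^\infty g(\kappa)e^{-\kappa s}d\kappa$ to the
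imaginary axis gives $\Omega_+-\Omega_-=\Omega_0$ at $t=0$. Hence
$u_1(\cdot,0)=u_2(\cdot,0)$. The operator $A_{x,0}$ of $\Omega_-$ is an
integral over $\kappa$ of nonnegative rank one operators. It is therefore a
limit of finite Riemann sums in trace norm, locally uniformly in $x$. The
determinant for such a sum has the form $\det(I+G_{\mathbf{s}}(x))$. Thus
$u_1(\cdot,0)\in\Xi_\infty$.

Suppose that $u_1(\cdot,t)=u_2(\cdot,t)$ for some $t>0$. Then
$$
 \Lambda(s)=\int_0^\infty\Re g(\kappa)\,e^{-\kappa s-2\kappa^3t}d\kappa
$$
equals $\Omega_0(s,t)$ for real $s$, and so is bounded on $\R$. It is also
bounded on $i\R$, and it is entire of order at most $3/2$. By the
Phragm\'en--Lindel\"of theorem in the four quadrants, $\Lambda$ is constant,
and hence $0$. This is impossible, since $\Re g\not\equiv0$ on $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.uniq}]
Assertion (iii) follows from Proposition~\ref{prop.trans} and
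Lemma~\ref{lem.tail}. In (ii), if a solution exists, then $u_0$ is limit
point at both ends. It has only one Weyl function, and Lemma~\ref{lem.uniq}
applies. For (i), let the solutions agree at an interior time $t_0$.
Proposition~\ref{prop.trans}\,(i) on $[t_0-\varepsilon,t_0]$ shows that
their common value is limit point at $-\infty$. By (ii) they agree for
$t\ge t_0$, and the change $(x,t)\mapsto(-x,-t)$ takes care of $t\le t_0$.
Finally, (iv) is Lemma~\ref{lem.example}.
\end{proof}

\section{Solvability of the KdV equation}
\label{sec:5}

We now come to the main result.

\begin{thm}\label{thm.exist}
Let $\sigma\in\Sigma_\infty$, and let $J$ be a nondegenerate interval
containing $0$.
\\
(i) Equation (\ref{kdv}) has a classical solution on $\R\times J$ with
$u(\cdot,0)=\psi(P^\sigma)$ if and only if
\begin{equation}\label{crit}
 \int_\R e^{2x\zeta+2t\zeta^3}\sigma(d\zeta)<\infty
 \qquad\mbox{for all }(x,t)\in\R\times J .
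\end{equation}
(ii) Under (\ref{crit}), exactly one such solution $u^\sigma$ satisfies
$u^\sigma(\cdot,t)\in\Xi_\infty$ for all $t\in J$, and it is $C^\infty$. If
$0$ is interior to $J$, there is no other classical solution.
\\
(iii) If $\sigma_n\to\sigma$ in $\Sigma_\infty$ and
$\sup_nh_{\sigma_n}(x,t)<\infty$ for each $(x,t)\in\R\times J$, then
$u^{\sigma_n}\to u^\sigma$ in $C^\infty(\R\times J)$. In particular,
$u^\sigma$ is a limit of multi-soliton solutions.
\end{thm}

Expressing (\ref{crit}) through the tail of $\sigma$, we obtain the exact
life span.

\begin{cor}
Put
$$
 T_+=\liminf_{r\to\infty}\frac{-\log\sigma([r,\infty))}{2r^3}\in[0,\infty].
$$
A classical solution on $\R\times[0,T]$ with initial value $\psi(P^\sigma)$
exists if $0<T<T_+$, and does not exist if $T>T_+$.
\end{cor}

\begin{rem}
(a) Let $\sigma(d\zeta)=e^{-|\zeta|^p}d\zeta$, $p>1$. For $p<3$, the real
analytic function $\psi(P^\sigma)$ is not the initial value of a classical
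solution on any strip. For $p=3$, a solution exists exactly when
$J\subset(-1/2,1/2)$. For $p>3$ it is global.

\noindent
(b) For $\sigma(d\zeta)=e^{-|\zeta|^3-\zeta^2}d\zeta$, the solution is
smooth on $\R\times[-1/2,1/2]$ and extends to no larger strip.

\noindent
(c) For $J=\R$, the sufficiency of (\ref{crit}) overlaps with \cite{KKZ},
where it is approached through Toeplitz operators. That paper also treats
the higher flows of the hierarchy, which we do not consider.
\end{rem}

The existence part is an a priori estimate for multi-soliton solutions,
which we give in two lemmas. Let $u$ be the multi-soliton solution with
initial value $\psi(P^\sigma)$, $\sigma\in\Sigma_0$, and let
$\sigma_{x,t}\in\Sigma_0$ correspond to $u(x+\cdot,t)$. Write $\av{\cdot}$
and $\dav{\cdot}$ for the integrals against $\sigma_{x,t}(d\zeta)$ and
$\sigma_{x,t}(d\zeta)\sigma_{x,t}(d\xi)$, and put $s_j=\av{\zeta^j}$. For a
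$C^1$ function $f$ of $\zeta$, set
$$
 Df(\zeta,\xi)=\frac{f(\zeta)-f(\xi)}{\zeta-\xi},\qquad
 Bf(\zeta,\xi)=\frac{\zeta^2f(\xi)-\xi^2f(\zeta)}{\zeta-\xi},
$$
both extended continuously to the diagonal.

\begin{lem}\label{lem.weak}
We have
\begin{equation}\label{mom.t}
 \partial_ts_j=\partial_x(s_{j+2}+s_0s_j),\qquad j\ge0,
\end{equation}
and, for every $C^1$ function $f(x,t,\zeta)$,
\begin{align}
 \partial_x\av f&=\av{f_x+2\zeta f}-\dav{Df},\label{weak.x}\\
 \partial_t\av f&=\av{f_t+2\zeta^3f}+\dav{Bf}-s_0\dav{Df}.\label{weak.t}
\end{align}
\end{lem}

\begin{proof}
The bounded potential $u(x+\cdot,t)$ has only one Weyl function, namely
$M_{\sigma_{x,t}}$, which therefore satisfies (\ref{ric.t}). The Laurent
coefficients of (\ref{ric.t}) at $k=\infty$ give (\ref{mom.t}).

For a polynomial $f(\zeta)$, (\ref{weak.x}) is (\ref{mom.x}). Since
$\partial_xs_0=2s_1$, (\ref{mom.t}) then gives
$$
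 \partial_t\av f=2\av{\zeta^3f}-\dav{D(\zeta^2f)}
 +2s_0\av{\zeta f}+2s_1\av f-s_0\dav{Df}.
$$
This is (\ref{weak.t}), because
$Bf=(\zeta+\xi)(f(\zeta)+f(\xi))-D(\zeta^2f)$. The product rule extends both
identities to polynomials in $(x,t,\zeta)$. By (B), all $\sigma_{x,t}$ are
supported in one compact interval. The general case thus follows by $C^1$
approximation in the integrated identities.
\end{proof}

\begin{lem}\label{lem.apriori}
Let $L,T>0$, and suppose that $h_\sigma(L+2,T)\le N$ and
$(s_0+s_2)(L,0)\le N$. Then, with $C$ depending only on $N$ and $T$,
$$
 \int_{-L}^L|u(x,t)|dx\le\int_{-L}^L|u(x,0)|dx+C,\qquad0\le t\le T .
$$
\end{lem}

\begin{proof}
Write $\zeta_+=\max\{\zeta,0\}$, and for $x\le L$, $t\le T$ put
$$
 F=\zeta_+^3\exp\{2(T-t)\zeta^3+2(L+1-x)\zeta\}.
$$
Both $F$ and $F/\zeta^2$ are nondecreasing in $\zeta$. Hence $DF\ge0$, and
$BF=-\zeta^2\xi^2D(F/\zeta^2)\le0$. Moreover
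$F_x+2\zeta F=F_t+2\zeta^3F=0$. By Lemma~\ref{lem.weak}, $\av F$ is
nonincreasing in both $x$ and $t$. Since $(1+\zeta)^2\le e^{2\zeta}$ and
$\zeta^3\le e^{2\zeta}$ for $\zeta\ge0$, we obtain
\begin{equation}\label{plus}
 \av{\zeta_+^3(1+\zeta)^2}(L,t)\le\av F(L,t)\le\av F(0,0)\le N,
 \qquad0\le t\le T .
\end{equation}

We now work on the segment $\{L\}\times[0,T]$, and first bound $s_1$ from
above. Put $f=(\zeta+1)_+^2$, $\alpha=\sigma_{L,t}([-1,\infty))$ and
$\beta=\av{(\zeta+1)_+}$. On $[-1,\infty)^2$,
$$
 Df=(\zeta+1)+(\xi+1),\qquad
 Bf=2\zeta\xi+\zeta+\xi\le2(\zeta+1)(\xi+1),
$$
while $Df\ge0$ and $Bf\le0$ elsewhere. As $s_0\ge\alpha$, (\ref{weak.t}) and
(\ref{plus}) give
$$
 \partial_t\av f\le2N+2\beta(\beta-\alpha^2),\qquad
 0\le\beta\le2\alpha+2N .
$$
If $\beta>\alpha^2$, then $\alpha^2<2\alpha+2N$, which bounds $\alpha$ and
$\beta$ in terms of $N$. So $\partial_t\av f\le C$ in all cases. Since
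$\av f\le2(s_0+s_2)\le2N$ at $t=0$, we get $s_1\le\av f\le C$.

Next, (\ref{weak.t}) for the functions $1$ and $\zeta^2$, together with
(\ref{plus}), gives
$$
 \partial_ts_0=2s_3+2s_0s_1\le2N+Cs_0,\qquad
 \partial_ts_2=2s_5-2s_0^2s_1\le2N+s_0^2(s_0+s_2).
$$
Gronwall's inequality bounds first $s_0$ and then $s_2$ on the segment.

Finally, $|u|=2s_0$ and $s_2+s_0^2\ge0$. By (\ref{mom.t}) with $j=0$,
$$
 \frac{d}{dt}\int_{-L}^L|u|\,dx\le2(s_2+s_0^2)(L,t)\le C .
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.exist}]
The change $u(x,t)\mapsto u(-x,-t)$ corresponds to
$\sigma\mapsto\tilde\sigma$, and $h_{\tilde\sigma}(x,t)=h_\sigma(-x,-t)$.
Each statement for positive times therefore has a counterpart for negative
times.

\emph{Necessity of (\ref{crit}).} Let $u$ be a classical solution, and let
$0<T\in J$. By Proposition~\ref{prop.trans}\,(i) and
Theorem~\ref{thm.weyl}, $M(0,0,\cdot)=M_\sigma$ on $Q_+$.
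Lemma~\ref{lem.tail} and (\ref{rho.sigma}) show that the part of
$h_\sigma(x,T)$ coming from $\zeta>0$ is finite. The rest is at most
$h_\sigma(x)$.

\emph{Existence.} Assume (\ref{crit}), and let $u_n$ be the multi-soliton
solution for $\sigma^{(n)}$. The initial values converge in $C^\infty$, and
$s_0+s_2$ is a polynomial in $u$ and $u_{xx}$. Together with (\ref{round}),
this shows that Lemma~\ref{lem.apriori} applies with $N$ independent of $n$,
for any $L>0$ and $0<T\in J$. Thus, for every compact $J'\subset J$, the set
$\{u_n(\cdot,t)\,|\,n\ge1,\ t\in J'\}$ is bounded in $L^1_{\rm loc}$. By
Theorem~\ref{thm.homeo}\,(iii), all $x$-derivatives of these functions are
locally uniformly bounded. Equation (\ref{kdv}) then bounds the derivatives
involving $t$. A subsequence of $\{u_n\}$ therefore converges in
$C^\infty(\R\times J)$ to a solution $u^\sigma$ with values in $\Xi_\infty$.

\emph{Uniqueness.} Let $u$ be a classical solution on $\R\times[0,T]$ with
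$u(\cdot,t)=\psi(P^{\mu_t})$ and $\mu_0=\sigma$. For $0<t<T$, $u(\cdot,t)$
is limit point at both ends, so $M(0,t,\cdot)=M_{\mu_t}$ by
Theorem~\ref{thm.weyl}. By Theorem~\ref{thm.homeo}\,(ii), $\mu_t\to\sigma$
as $t\downarrow0$. Hence $M(0,0,\cdot)=M_\sigma$, and Lemma~\ref{lem.uniq}
shows that there is only one such $u$. The last assertion of (ii) is
Theorem~\ref{thm.uniq}\,(i).

\emph{Continuity.} Let $\sigma_n$ be as in (iii). By Fatou's lemma, $\sigma$
satisfies (\ref{crit}). The existence proof bounds
$\sup_{0\le t\le T}\int_{-L}^L|u^{\sigma_n}(x,t)|dx$ in terms of $L$, $T$,
the values of $h_{\sigma_n}$ at the corners of $[0,L+2]\times[0,T]$, and the
$C^2$ norm of $\psi(P^{\sigma_n})$ on $[-L,L]$. These quantities are bounded
in $n$. As above, $\{u^{\sigma_n}\}$ is precompact in
$C^\infty(\R\times J)$, and each limit point is a solution with values in
$\Xi_\infty$ and initial value $\psi(P^\sigma)$. By uniqueness it is
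$u^\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} C. Bennewitz, A proof of the local Borg--Marchenko theorem,
Comm. Math. Phys. {\bf 218} (2001), 131--132.

\bibitem{CKV} A. Chapouto, R. Killip and M. Vi\c{s}an, Bounded solutions of
KdV: uniqueness and the loss of almost periodicity, arXiv:2209.07501.

\bibitem{CL} E. A. Coddington and N. Levinson, Theory of Ordinary
Differential Equations, McGraw-Hill, New York, 1955.

\bibitem{CK} A. Cohen and T. Kappeler, Nonuniqueness for solutions of the
Korteweg--de Vries equation, Trans. Amer. Math. Soc. {\bf 312} (1989),
819--840.

\bibitem{HMR} I. Hur, M. McBride and C. Remling, The Marchenko
representation of reflectionless Jacobi and Schr\"odinger operators,
Trans. Amer. Math. Soc. {\bf 368} (2016); arXiv:1401.7704.

\bibitem{IT} N. Ikeda and S. Taniguchi, Quadratic Wiener functionals,
Kalman--Bucy filters, and the KdV equation, Adv. Stud. Pure Math. {\bf 41}
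(2004), 167--187.

\bibitem{KPST} T. Kappeler, P. Perry, M. Shubin and P. Topalov, Solutions of
mKdV in classes of functions unbounded at infinity, J. Geom. Anal. {\bf 18}
(2008), 443--477.

\bibitem{Kato} T. Kato, On the Cauchy problem for the (generalized)
Korteweg--de Vries equation, Adv. Math. Suppl. Stud. {\bf 8} (1983),
93--128.

\bibitem{KKZ} X. Kong, S. Kotani and S. Zhang, Global flows for the KdV
hierarchy with initial conditions having no restriction on Schr\"odinger
spectra, arXiv:2611.29422.

\bibitem{K} S. Kotani, KdV flow on generalized reflectionless potentials,
Zh. Mat. Fiz. Anal. Geom. {\bf 4} (2008), 490--528.

\bibitem{LY} M. Luki\'c and G. Young, Uniqueness of solutions of the
KdV-hierarchy via Dubrovin-type flows, arXiv:1910.10237.

\bibitem{L} D. Sh. Lundina, Compactness of sets of reflectionless
potentials, Teor. Funktsii Funktsional. Anal. i Prilozhen. {\bf 44} (1985),
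57--66.

\bibitem{Mbook} V. A. Marchenko, Sturm--Liouville Operators and
Applications, Birkh\"auser, Basel, 1986.

\bibitem{M} V. A. Marchenko, The Cauchy problem for the KdV equation with
non-decreasing initial data, in: What is Integrability? (V. E. Zakharov,
ed.), Springer, Berlin, 1991, 273--318.

\bibitem{P} C. P\"oppe, The Fredholm determinant method for the KdV
equations, Physica D {\bf 13} (1984), 137--160.

\bibitem{R} A. Rybkin, On the evolution of a reflection coefficient under
the Korteweg--de Vries flow, J. Math. Phys. {\bf 49} (2008), 072701.

\bibitem{T} S. Taniguchi, Brownian sheet and reflectionless potentials,
arXiv:math/0507229.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, A scheme for integrating the
nonlinear equations of mathematical physics by the method of the inverse
scattering problem.~I, Funct. Anal. Appl. {\bf 8} (1974), 226--235.

\end{thebibliography}

\end{document}
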